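\documentclass[leqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\arccot}{arccot}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Finitely many test subvarieties]{Finitely many test subvarieties for deformed Hermitian Yang-Mills and Z-critical equations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
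We prove that on a compact Kähler manifold of any dimension, solvability of the rank one Z-critical equation is decided by finitely many intersection numbers, uniformly over compact sets of cohomological data. The coefficients are arbitrary closed forms subject to an open pointwise condition. This condition is the volume form hypothesis on surfaces, and it always holds for the J-equation and the supercritical deformed Hermitian Yang-Mills equation. The proof includes a Nakai-Moishezon criterion for this class of equations.

Two examples on threefolds show that the pointwise condition cannot be dropped, and that the number of walls through a point cannot be bounded in terms of the Picard number.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Solvability of several equations of Kähler geometry is governed by a criterion of Nakai-Moishezon type, with one inequality for each subvariety. On surfaces, Khalid and Sjöström Dyrefelt \cite{KSD1} showed that finitely many negative curves suffice, uniformly over compact sets of data, and bounded their number in terms of the Picard number $\rho(X)$. Their theorem covers the J-equation, the deformed Hermitian Yang-Mills (dHYM) equation and, under the volume form hypothesis, the Z-critical equation of Dervan-McCarthy-Sektnan \cite{DMS}. It yields a PDE counterpart of the locally finite walls in Bridgeland stability. They suggested that a similar statement should hold in higher dimension.

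\begin{question}\label{Q}
In dimension $n\geq 3$, can solvability be tested on finitely many subvarieties, uniformly over compact sets of data? If so, is their number controlled by $\rho(X)$?
\end{question}

We answer the first part positively, under an extension of the volume form hypothesis, and the second part negatively.

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\geq2$, with Kähler cone $\mathcal C_X$. Let $\Theta=1+\Theta_1+\dots+\Theta_n$, where $\Theta_k$ is a smooth closed real $(k,k)$-form, and put
$$P_k(\chi):=\sum_{j=0}^k\frac{\chi^j}{j!}\wedge\Theta_{k-j}.$$
Given $\alpha\in H^{1,1}(X,\RR)$, we study the equation
\begin{equation}\label{eq}
P_n(\chi)=0,\qquad \chi\in\alpha .
\end{equation}
The Z-critical equation of a line bundle, with lifted stability data $(\theta,\rho,\tilde U)$ and phase $\varphi$, is the case $\Theta=c_0^{-1}(\sum c_k\theta^k)\wedge\tilde U$. Here $c_k=\operatorname{Im}(e^{-\sqrt{-1}\varphi}\rho_k)$, and $c_0\ne0$ as in \cite{KSD1}. Since $\tilde U$ is arbitrary, this is in general not an equation for the eigenvalues of $\chi$.

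We call a real $(k,k)$-form positive if it restricts to a positive volume form on every complex $k$-plane. For a complex subspace $E\subseteq T_xX$ of dimension $p$, let $\Gamma(E)$ be the open set of real $(1,1)$-forms $A$ on $E$ with $P_k(A)>0$ for $1\le k\le p$.

\begin{definition}
The form $\Theta$ is \emph{admissible} if for every such $E$ with $p\geq2$ and every $A\in\partial\Gamma(E)$:
\begin{enumerate}
\item[(H1)] $P_k(A)>0$ for all $k<p$ (and hence $P_p(A)=0$);
\item[(H2)] $B^2\wedge P_{p-2}(A)<0$ for every real $(1,1)$-form $B\neq0$ on $E$ with $B\wedge P_{p-1}(A)=0$.
\end{enumerate}
Equation \eqref{eq} is \emph{solvable} if it has a smooth solution with $P_k(\chi)>0$ for all $k<n$.
\end{definition}

Condition (H1) is ellipticity, and (H2) says that $\partial\Gamma(E)$ has definite second fundamental form. Admissibility is open in the $C^0$ topology (Lemma \ref{lem:compact}). Let $\mathcal S$ be the set of pairs $d=([\Theta],\alpha)$ such that $[\Theta]$ has an admissible representative and $\int_XP_n(\alpha)=0$.

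Subvarieties are irreducible and of positive dimension, and $X$ is one of them. For a subvariety $V$ of dimension $p$ we write
$$I_{V,k}(d):=\int_VP_k(\alpha)\cdot[\omega]^{p-k}\quad(0\le k\le p),\qquad I_V:=I_{V,p}.$$
We call $V$ \emph{rigid} if only finitely many subvarieties occur as components of effective real cycles homologous to $V$. In particular, no multiple of $V$ moves.

\begin{theorem}[Main theorem]\label{thm:main}
For every compact set $K\subseteq\mathcal S$ there is a finite set $\mathcal V_K$ of rigid proper subvarieties of $X$ such that, for every $d=([\Theta],\alpha)\in K$ and every admissible representative $\Theta$, the following are equivalent.
\begin{enumerate}
\item Equation \eqref{eq} is solvable.
\item $I_{V,k}(d)>0$ for all subvarieties $V$ and all $k\le\min(\dim V,n-1)$.
\item The inequalities in \emph{(2)} hold for $V\in\mathcal V_K\cup\{X\}$.
\end{enumerate}
\end{theorem}

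\begin{remark}
\begin{enumerate}
\item For $n=2$, admissibility is exactly the volume form hypothesis. Every solution then satisfies $P_1(\chi)>0$, after possibly changing the signs of $\chi$ and $\Theta_1$. The condition $I_{X,1}>0$ plays the role of the sign $s$ in \cite{KSD1}.
\item For $n=3$, admissibility amounts to two explicit inequalities, and (H2) follows from (H1). See Proposition \ref{prop:ex}.
\item If $X$ has no rigid proper subvariety, for instance if $X$ is homogeneous, then only the $n-1$ inequalities $I_{X,k}>0$, $1\le k<n$, remain.
\end{enumerate}
\end{remark}

\subsection{Main results for the dHYM equation and the J-equation}
Let $\theta\in\beta$ be a Kähler form and let $\lambda_j$ be the eigenvalues of $\chi$ with respect to $\theta$. The supercritical dHYM equation is $\sum_j\arccot\lambda_j=\phi$, with $\phi\in(0,\pi)$. It is the case $\Theta=\cos\theta-\cot\phi\,\sin\theta$ of \eqref{eq}, and this form is always admissible. So Theorem \ref{thm:main} applies to every compact set of triples $(\phi,\beta,\alpha)$ satisfying the topological constraint, with no further hypothesis. By openness and scaling it also applies to $\Theta\wedge\tilde U$, for any fixed $\tilde U$ such as $\sqrt{\mathrm{Td}(X)}$, once $\theta$ is replaced by a large multiple.

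For the generalised Monge-Ampère equations, which include the J-equation, only the numbers $I_V$ are needed. The next statement includes the degenerate equations of this family, which are not admissible.

\begin{theorem}\label{thm:gMA}
Let $K\subseteq[0,\infty)^n\times\mathcal C_X\times\mathcal C_X$ be a compact set of triples $(c,\beta,\alpha)$ with $I_X=0$, where $\Theta=1-\sum_{k=1}^nc_k\theta^k$ and $\theta\in\beta$ is any Kähler form. There are rigid proper subvarieties $V_1,\dots,V_\ell$ such that, for data in $K$, equation \eqref{eq} is solvable if and only if $I_{V_i}>0$ for all $i$.
\end{theorem}

\subsection{Null subvarieties and the wall-chamber decomposition}
We call $d=([\Theta],\alpha)$ \emph{semistable} if all $I_{V,k}(d)\geq0$. In that case a subvariety $V$ is \emph{null} if $I_V(d)=0$.

\begin{theorem}\label{thm:gap}
Let $\Theta$ be admissible and let $d=([\Theta],\alpha)$ be semistable.
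\begin{enumerate}
\item There are finitely many null subvarieties, and they are rigid.
\item There is $\eps>0$ such that $I_{V,k}(d)\geq\eps\int_V\omega^{\dim V}$, unless $V$ is null and $k=\dim V$.
\item The classes of the null divisors are linearly independent. Their number is at most $\rho(X)$, and at most $\rho(X)-1$ if $X$ is projective.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:wall}
Let $d_0\in\mathcal S$ be semistable, for example a boundary point of the solvable locus, and let $V_1,\dots,V_\ell$ be its proper null subvarieties. Near $d_0$, the solvable locus is $\{I_{V_1}>0,\dots,I_{V_\ell}>0\}$, and each wall $\{I_{V_i}=0\}$ is a smooth real algebraic hypersurface of $\mathcal S$.
\end{corollary}

Two natural strengthenings of Theorem \ref{thm:main} are false.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item On some projective threefold there is a compact family of equations \eqref{eq}, whose forms $\Theta$ are limits of admissible forms, such that no finite set of inequalities $I_{V,k}>0$ characterizes solvability.
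\item For every $N$ there are a projective threefold with $\rho(X)=11$ and a point of $\mathcal C_X\times\mathcal C_X$ near which at least $N$ such inequalities are needed to characterize solvability of the J-equation.
\end{enumerate}
\end{theorem}

We do not know whether (H2) alone can be omitted when $n\geq4$. We do not treat higher rank, or dHYM phases outside the supercritical range.

\subsection{Relation to earlier work}
Numerical criteria were proved for the J-equation and the supercritical dHYM equation in \cite{Chen,Song,CLT}, and for generalised Monge-Ampère equations in \cite{DaP}. Fang-Ma \cite{FM} allow coefficients $-\Theta_k$ that are positive forms subject to a structural condition. Chen-Nie-Xu \cite{CNX} and Fu-Li-Zhang-Zhang \cite{FLZZ1} treat Lin's right-Noetherian equations \cite{Lin}, where $\Theta$ is a polynomial in one Kähler form. Delloque \cite{Del} has recently begun a study of existence from subsolutions for non-spectral equations, which is related to our Section \ref{sec:pde}.

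Finite testing in higher dimension was obtained in \cite{KSD2}, assuming that certain auxiliary classes are modified Kähler. For the J-equation, parts (1) and (2) of Theorem \ref{thm:gap} are essentially due to Liu \cite{Liu}, after work of Sivaram-Sjöström Dyrefelt \cite{SSD}. Finite testing for that equation follows readily from Liu's theorem. For the J-equation and the dHYM equation, part (3) follows from \cite{FZ,FYZZ}. For right-Noetherian equations, \cite{FLZZ2} proves a Collins-Tosatti theorem and the analyticity of null loci, which gives finiteness of the null subvarieties when the roots are strictly separated, as for dHYM.

The results just listed on null subvarieties all concern equations for the eigenvalues of $\chi$. Theorem \ref{thm:main} holds on an open set in the space of \emph{all} coefficients, as the theorem on surfaces does. To our knowledge both of its equivalences are new in this generality.

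Several steps adapt known ideas. Lamari's duality \cite{Lam} was used to produce Kähler currents by Chiose and by Popovici \cite{Pop}, and a convex version appears in \cite{FLZZ1}. The gluing follows \cite{BK,Chen}, the descent through subvarieties follows \cite{KSD2,SSD,Liu}, and the perturbation of the top coefficient appears in \cite{Chen,FLZZ1}. The main new device is to solve, on a resolution of a subvariety, an auxiliary Bellman equation that approximates the \emph{support function} of $\Gamma$. This needs no symmetry and no mass concentration, and the degeneracy of the resolution does not affect it.

\subsection{Outline of the paper}
Section \ref{sec:pre} contains the pointwise algebra, and Section \ref{sec:pde} an existence theorem. In Section \ref{sec:main} we prove Theorems \ref{thm:main} and \ref{thm:gap} and Corollary \ref{cor:wall}. Theorems \ref{thm:gMA} and \ref{thm:sharp} are proved in Sections \ref{sec:gMA} and \ref{sec:ex}.

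\section{Preliminaries}\label{sec:pre}

\subsection{The sets $\Gamma(E)$ and their support function}
We write $dd^c=\sqrt{-1}\partial\bar\partial$. The identity $P_k(A+B)=\sum_jP_{k-j}(A)\wedge B^j/j!$ shows that $\overline\Gamma(E)$ is defined by the inequalities $P_k\geq0$, and that for $k\geq1$
\begin{equation}\label{mono}
P_k(A+B)\geq P_k(A)+B^k/k!\qquad\text{if }A\in\overline\Gamma(E),\ B\geq0 .
\end{equation}
The set $\Gamma(E)$ contains all large multiples of $\omega$ and lies in $\{A>-\Theta_1\}$.

We call $\Theta$ \emph{convex} if, for every $E$, the set $\Gamma(E)$ is convex and $P_{\dim E}$ vanishes on its boundary. Admissible forms are convex. Indeed, $\Gamma(E)$ is connected by \eqref{mono} and locally convex by (H1) and (H2), hence convex by the Tietze-Nakajima theorem.

\begin{lemma}\label{lem:ext}
Let $\Theta$ be convex and $\Pi\subseteq E$. Let $A,B$ be forms on $E$ with $A|_\Pi\in\Gamma(\Pi)$, $B\geq0$ and $\ker B=\Pi$. Then $A+tB\in\Gamma(E)$ for large $t$.
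\end{lemma}
\begin{proof}
Suppose first that $\Pi$ is a hyperplane, and choose $s_0>0$ with $A+s_0\omega\in\Gamma(E)$. For large $t$,
$$P_p(A+s\omega+tB)=P_p(A+s\omega)+tB\wedge P_{p-1}(A+s\omega)>0\qquad(0\le s\le s_0).$$
So this segment avoids $\partial\Gamma(E)$, and it ends in $\Gamma(E)$. In general, use this case along a flag to extend $(A-\eps\omega)|_\Pi\in\Gamma(\Pi)$ to some $A'\in\Gamma(E)$. Then $A+tB\geq A'$ for large $t$.
\end{proof}

For a semipositive $(1,1)$-vector $a=\sum\sigma_l\otimes\bar\sigma_l$ at $x$, let $\langle a,A\rangle=a^{i\bar j}A_{i\bar j}$, and let $\im a$ be the span of the $\sigma_l$. The \emph{support function} of $\Theta$ is
$$h(a):=\inf\{\langle a,A\rangle:A\in\Gamma(T_xX)\}.$$
It is concave and homogeneous on each fibre, and $|h(a)|\le C\langle a,\omega\rangle$.

\begin{lemma}\label{lem:h}
Let $\Theta$ be convex. Then $A\in\overline\Gamma(E)$ if and only if $\langle a,A\rangle\geq h(a)$ whenever $\im a\subseteq E$. Moreover $h$ is continuous in $(x,a)$.
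\end{lemma}
\begin{proof}
By Lemma \ref{lem:ext}, restriction $\Gamma(T_xX)\to\Gamma(E)$ is onto. By \eqref{mono}, a linear functional bounded below on $\Gamma(E)$ is semipositive. The first claim follows by separation.

Upper semicontinuity holds because $\bigcup_x\Gamma(T_xX)$ is open. For lower semicontinuity let $a_j\to a\neq0$, and choose $A_j\in\Gamma(T_{x_j}X)$ with $\langle a_j,A_j\rangle\le h(a_j)+1/j$. Diagonalizing, write $a_j=a_j'+a_j''$ with both terms semipositive, $a_j''\to0$, and $a_j'$ of the same rank as $a$. As $A_j\geq-C\omega$, we have $\langle a'_j,A_j\rangle\le h(a_j)+o(1)$. So the restrictions of $A_j$ to $\im a_j'$ are bounded. Their limit points lie in $\overline\Gamma(\im a)$, and therefore $h(a)\le\liminf h(a_j)$.
\end{proof}

\subsection{A compact model of the boundary}
Replacing $\Theta$ by $\Theta\wedge e^{-C\omega}$ translates all the sets $\Gamma(E)$ by $C\omega$. In this subsection we may therefore assume $-\Theta_1>\omega$. In a frame of $T_xX$, put
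$$Q(M):=\frac{P_n(A)}{A^n/n!},\qquad A=M^{-1}.$$
By Jacobi's formula for the minors of an inverse, $Q$ is a linear combination of minors of $M$. So it is a polynomial with $Q(0)=1$, and it is affine in rank one directions. If $M\geq0$ has image $E$ of dimension $p$, then $A=M^{-1}$ is a positive form on $E$, and $Q(M)=P_p(A)/(A^p/p!)$. To see this, let $t\to\infty$ in $A\oplus t\,\mathrm{Id}$.

For $M\geq 0$ let $\mu(M)=\min_{0\le N\le M}Q(N)$. Writing $N=M^{1/2}RM^{1/2}$ with $0\le R\le1$ shows that $\mu$ is continuous in $(\Theta,x,M)$. We have $N\le M$ if and only if $\im N\subseteq E$ and $N^{-1}\geq M^{-1}|_{\im N}$. So by \eqref{mono}, $\mu(M)>0$ means $M^{-1}\in\Gamma(E)$, and $\mu(M)\geq0$ means $M^{-1}\in\overline\Gamma(E)$. Thus
$$\Sigma:=\{(x,M):M\geq0,\ \mu(M)=0\}$$
parametrizes all the boundaries $\partial\Gamma(E)$ at once. It is compact, avoids $M=0$, and varies upper semicontinuously with $\Theta$. Define a Hermitian matrix $G$ by $dQ_M(N)=-\tr(GN)$.

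\begin{lemma}\label{lem:compact}
The form $\Theta$ is admissible if and only if there is $\eps>0$ such that, on $\Sigma$ and in unitary frames, $G>0$ and
\begin{equation}\label{unif}
2\tr\big(GN(M+\eps)^{-1}N\big)-d^2Q_M(N,N)+\eps^{-1}(\tr GN)^2>\eps|N|^2
\end{equation}
for all Hermitian $N\ne0$. In particular, admissibility is $C^0$-open.
\end{lemma}
\begin{proof}
Assume (H1), so that $Q=0$ on $\Sigma$. Let $M\in\Sigma$ have image $E$, and let $A=M^{-1}$. For $0\neq w\in E$ we have $dQ_M(ww^*)<0$, because $P_{p-1}(A)>0$. In particular $dQ_M(M)<0$. Suppose that $dQ_M(ww^*)\geq0$ for some $w\notin E$. Then there are $c,C>0$ such that, for $s<1$ close to $1$ and $t\geq 0$,
$$Q(sM+tww^*)=Q(sM)+t\,dQ_{sM}(ww^*)\geq(c-Ct)(1-s).$$
So for $0\le t<c/C$ these matrices avoid $\Sigma$. Since $\mu(sM)>0$, they all have $\mu>0$. Letting $s\to1$ gives $A\oplus t^{-1}\in\overline\Gamma(E\oplus\mathbb Cw)$. As $P_p(A)=0$ on $E$, this contradicts (H1). Hence $G>0$.

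Conversely, assume $G>0$ on $\Sigma$ and let $M\in\Sigma$. If $0\le N\le M$, $N\neq M$ and $Q(N)=0$, then $N\in\Sigma$. So $Q(N+t(M-N))<0$ for small $t>0$, contradicting $\mu(M)=0$. This proves (H1).

Given (H1), condition (H2) says that the Hessian of $A\mapsto Q(A^{-1})$ is negative definite on the tangent spaces of $\partial\Gamma(E)$. With $N=MBM$, this reads
$$2\tr(GNM^{-1}N)-d^2Q_M(N,N)>0\quad\text{if }N\neq0,\ \im N\subseteq E,\ \tr GN=0.$$
As $\eps\downarrow0$, the difference of the two sides of \eqref{unif} increases to this quantity for such $N$, and to $+\infty$ for all other $N\neq0$. The equivalence follows from compactness of $\Sigma\times\{|N|=1\}$. Openness follows from upper semicontinuity of $\Sigma$.
\end{proof}

\subsection{Admissible equations}

\begin{proposition}\label{prop:ex}
Let $\theta$ be a Kähler form.
\begin{enumerate}
\item The form $1-\theta-b\,\theta^n$ is admissible for $b\geq0$. The case $b=0$ is the J-equation.
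\item For $\phi\in(0,\pi)$ the form $\cos\theta-\cot\phi\,\sin\theta$ is admissible, and $\Gamma(E)=\{\sum\arccot\lambda_j<\phi\}$.
\item For $n=2$, $\Theta$ is admissible if and only if $\Theta_1^2-2\Theta_2>0$.
\item For $n=3$, $\Theta$ is admissible if and only if $\Theta_1^2-2\Theta_2=\gamma^2$ for a Hermitian metric $\gamma$, and $\Theta_1^3-3\Theta_1\wedge\Theta_2+3\Theta_3<\gamma^3$.
\end{enumerate}
\end{proposition}
\begin{proof}
All the statements are pointwise.

(1) Here $\Gamma(E)=\{A>0:\tr A^{-1}+b'\det A^{-1}<1\}$, where $b'\geq0$, and $b'=0$ if $p<n$. The defining function has positive definite Hessian, and it strictly decreases on restriction to a proper subspace.

(2) Put $\vartheta_E=\sum\arccot\lambda_j(A|_E)$. On $E$, the form $P_p(A)$ is a positive multiple of $\sin(\phi-\vartheta_E)\theta^p$. By interlacing, $0<\vartheta_E-\vartheta_\Pi<\pi$ for every hyperplane $\Pi\subset E$. Induction on $p$ gives the description of $\Gamma(E)$, and (H1). For (H2) we follow Yuan \cite{Yuan}. The Hessian of $\vartheta_E$ is
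$$\sum_{i\neq j}\frac{(\lambda_i+\lambda_j)|B_{i\bar j}|^2}{(1+\lambda_i^2)(1+\lambda_j^2)}+2\sum_i\lambda_it_i^2,\qquad t_i=\frac{B_{i\bar i}}{1+\lambda_i^2},$$
and tangency means $\sum t_i=0$. Since $\phi<\pi$, we have $\lambda_i+\lambda_j>0$ for $i\neq j$. So positivity is clear if the least eigenvalue $\lambda_1$ is nonnegative. If $\lambda_1<0$, superadditivity of the tangent gives $\sum_{i>1}\lambda_i^{-1}<|\lambda_1|^{-1}$. By Cauchy-Schwarz, $|\lambda_1|t_1^2<\sum_{i>1}\lambda_it_i^2$ unless $t=0$.

(3) With $A'=A+\Theta_1$ we have $P_1=A'$ and $2P_2=A'^2-(\Theta_1^2-2\Theta_2)$. If the inequality fails, $A'=0$ violates (H1). If it holds, $\Gamma=\{A'>0,\det A'>c\}$ with $c>0$, which satisfies (H1) and (H2).

(4) By (3), the conditions on $2$-planes say that $\Theta_1^2-2\Theta_2$ is positive. In dimension three this means that it is a square $\gamma^2$. Then $6P_3=A'^3-3A'\wedge\gamma^2+2b\gamma^3$, and the second inequality says $b<1$. If $b\geq1$, then $A'=\gamma$ violates (H1). If $|b|<1$, the sets $\Gamma$ are translates of those in (2), with $b=-\cos\phi$ and $\theta=\gamma\sin\phi$. If $b\le-1$, they are translates of those in (1), in the variable $A'+\gamma$.
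\end{proof}

\section{An existence theorem for Bellman equations}\label{sec:pde}

Let $(Y,\eta)$ be a compact connected Kähler manifold of dimension $q$. Let $\DD$ be the compact bundle of semipositive $(1,1)$-vectors $a$ with $\langle a,\eta\rangle=1$. For a continuous, fibrewise concave function $h$ on $\DD$, extended homogeneously, put
$$F_h(A):=\min_{a\in\DD_y}\big(\langle a,A\rangle-h(a)\big).$$
This function is concave and increasing in $A$, and $F_h(A+t\eta)=F_h(A)+t$. If $F_h(A)\geq0$ then $A\geq-C\eta$. Normal coordinates are always taken from a fixed compact family realizing every unitary frame.

\begin{definition}
The function $h$ is \emph{regular} if the following two conditions hold.
\begin{enumerate}
\item $F_h$ is smooth, and its derivative $a=a(A)\in\DD$ is positive definite. Then $a(A)$ is the unique minimizer.
\item There is $C$ such that every smooth local form $A$ with $F_h(A)\equiv0$, closed or not, satisfies $A+C\eta\geq\eta$ and, at the centre of normal coordinates,
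\begin{equation}\label{reg}
a^{i\bar j}\partial_1\bar\partial_1A_{i\bar j}\geq\frac{a^{i\bar j}\,\partial_1A_{i\bar1}\,\overline{\partial_1A_{j\bar1}}}{A_{1\bar1}+C}-C .
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reg}
\emph{(a)} The support function of an admissible form on $(X,\omega)$ is regular.

\emph{(b)} Every continuous, fibrewise concave $h$ is a uniform limit of regular functions.
\end{lemma}
\begin{proof}
(a) By Lemma \ref{lem:h}, $F_h$ is continuous and $A-F_h(A)\omega\in\partial\Gamma(T_xX)$. So condition (1) follows from (H1) and the implicit function theorem.

A translation by a multiple of $\omega$ only changes $C$, so we may use Lemma \ref{lem:compact}. We have $M=A^{-1}\in\Sigma$ and $a=MGM/\tr(MGM)$. The denominator lies between positive constants, since $\Sigma$ is compact. Let a prime denote the derivative along $\operatorname{Re}z_1$ or $\operatorname{Im}z_1$, and put $N=M'=-MA'M$. Then $M''=-MA''M+2NM^{-1}N$. Differentiating $Q(M)=0$ once gives $\tr GN=O(1)$. Differentiating again and using \eqref{unif} gives
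\begin{align*}
\tr(MGMA'')&=2\tr(GNM^{-1}N)-d^2Q(N,N)+O(1+|N|)\\
&\geq2\tr\big(GN(M^{-1}-(M+\eps)^{-1})N\big)-C .
\end{align*}
Now $M(M^{-1}-(M+\eps)^{-1})M=R$, where $R:=(A+\eps^{-1})^{-1}$. So $\tr(aA'')\geq2\tr(aA'RA')-C$. Adding the two directions and dropping a nonnegative term, we get
$$\tr(a\,\partial_1\bar\partial_1A)\geq\tr\big(a\,(\partial_1A)R(\partial_1A)^*\big)-C.$$
Finally $R\geq e_1e_1^*/(A_{1\bar1}+\eps^{-1})$ by Cauchy-Schwarz, which gives \eqref{reg}.

(b) On one fibre, $h$ is uniformly close to a minimum of finitely many affine functions, and hence to a smooth concave function. Using unitary trivializations and a partition of unity, we approximate $h$ by a fibrewise concave $\tilde h$ that is smooth on a neighbourhood of $\DD$. We claim that $h'=\tilde h+\eps(\det_\eta a)^{1/q}$ is regular.

On the interior of $\DD_y$ the last term has negative definite Hessian. At a boundary point its derivative towards the interior is $+\infty$. So the minimizer is unique, positive definite and smooth in $(y,A)$. This gives (1).

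For (2), write $a=\sum_{l=1}^q\sigma_l\otimes\bar\sigma_l$ at the centre. Given $b\in\mathbb C^q$, define $a(\zeta)$ at the point $\zeta e_1$ by the vectors $\sigma_l+\zeta b_le_1$. The function $\langle a(\zeta),A\rangle-h'(a(\zeta))$ is nonnegative and vanishes at $\zeta=0$. At that point,
$$\partial_\zeta\bar\partial_\zeta\, h'(a(\zeta))\geq-C(1+|b|^2).$$
For $\tilde h$ this holds by smoothness. The determinant term has the form $e^f$, where $f$ is harmonic up to $q^{-1}\log\det(\eta_{i\bar j})$, so its Laplacian is bounded below. Therefore
$$a^{i\bar j}\partial_1\bar\partial_1A_{i\bar j}+2\operatorname{Re}\sum_l\bar b_l\,\sigma_l^i\partial_1A_{i\bar1}+(A_{1\bar1}+C)|b|^2\geq-C .$$
The choice $b_l=-\sigma_l^i\partial_1A_{i\bar1}/(A_{1\bar1}+C)$ gives \eqref{reg}.
\end{proof}

\begin{theorem}\label{thm:pde}
Let $h$ be regular, and let $\chi$ be a smooth closed real $(1,1)$-form with $\langle a,\chi\rangle>h(a)$ for every $a\in\DD$ of rank less than $q$. Then there is a smooth $\chi'\in[\chi]$ such that either $F_h(\chi')>0$ everywhere, or $F_h(\chi')$ is a constant $c\le0$.
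\end{theorem}
\begin{proof}
Write $F=F_h$ and assume that the first alternative fails. Let $g_\infty(y)$ be the minimum of $\langle a,\chi\rangle-h(a)$ over the singular $a\in\DD_y$, with $g_\infty=+\infty$ if $q=1$. Then $g_\infty>0$ by hypothesis, and $g_\infty>g_0:=F(\chi)$ by regularity. Choose a smooth $g_1$ with $\max(g_0,0)<g_1<g_\infty$. Put $g_2=0$, and define $g_s$ for $s\in[0,2]$ by piecewise linear interpolation. As in the two-step path of \cite{CJY}, we solve
$$F(\chi+dd^cu)=g_s+c,\qquad\sup u=0,\quad c\in\RR .$$
There is a solution at $s=0$. The linearization $L=a^{i\bar j}\partial_i\bar\partial_j$ has index zero. By the maximum principle its kernel is $\RR$ and its image does not contain $1$. So the set of solvable $s$ is open.

We always have $c\le0$. For $s\le1$ this is seen at a maximum of $u$, and for $s\geq1$ it holds because the first alternative fails. A minimum of $u$ gives a lower bound for $c$. Thus $g:=g_s+c$ is bounded in every $C^k$, $g\le g_1$, and $\chi':=\chi+dd^cu\geq-C\eta$. It remains to prove a priori estimates.

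\emph{Second order.} Apply \eqref{reg} to $A=\chi'-g\eta$. Since $\chi'$ is closed,
$$\partial_1A_{i\bar1}=\partial_i\chi'_{1\bar1}+O(1),\qquad\partial_1\bar\partial_1A_{i\bar j}=\partial_i\bar\partial_j\chi'_{1\bar1}+O(1).$$
With the elementary inequality $|v+e|^2/t+|e|^2\geq|v|^2/(t+1)$, this gives
$$L\chi'_{1\bar1}\geq\frac{|\partial\chi'_{1\bar1}|_a^2}{\chi'_{1\bar1}+C_1}-C_1,\qquad\text{hence}\qquad L\log\Big(\frac{\chi'_{1\bar1}}{\eta_{1\bar1}}+C_1\Big)\geq-C_2$$
at the centre of the coordinates.

For small $\kappa>0$, the compact set $\DD'=\{a\in\DD:\langle a,\chi\rangle-h(a)\le g_1+\kappa\}$ contains no singular element. Put $\Lambda=C_2/\kappa$. Take a maximum point of $\log(\lambda_{\max}(\chi')+C_1)-\Lambda u$, with $e_1$ a top eigenvector there. Replacing $\lambda_{\max}$ by $\chi'_{1\bar1}/\eta_{1\bar1}$ preserves the local maximum. As $\langle a,\chi'\rangle=h(a)+g$, we obtain
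$$0\geq-C_2+\Lambda\big(\langle a,\chi\rangle-h(a)-g\big).$$
So $a\in\DD'$, and $a$ is uniformly positive definite. Since $\langle a,\chi'\rangle$ is bounded, so is $\chi'$ at this point. Hence $\chi'\le Ce^{\Lambda(u-\inf u)}\eta$ on $Y$.

\emph{Order zero} (compare \cite{Wei}). The function $f=e^{-\Lambda(u-\inf u)}$ satisfies $\max f=1$ and $\Delta f\geq-\Lambda f\Delta u\geq-C$. The mean value inequality on a small fixed ball about the maximum gives $\int_Yf\eta^q\geq C^{-1}$. So $u\le\inf u+C$ on a set whose volume is bounded below. But $u$ is bounded in $L^1$, because $dd^cu\geq-C\eta$ and $\sup u=0$. Thus $u$ and $dd^cu$ are bounded.

\emph{Higher order.} The equation is now concave and uniformly elliptic. For such equations, bounds on $u$ and $dd^cu$ imply a $C^{2,\gamma}$ bound \cite[Theorem 1.2]{TWWY}. Schauder theory bounds all derivatives. So there is a solution at $s=2$.
\end{proof}

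\section{Proof of the main theorem}\label{sec:main}

\subsection{The key proposition}

\begin{proposition}\label{prop:key}
Let $\Theta$ be convex, let $Y\subseteq X$ be a subvariety of dimension $q$ with $\int_YP_q(\alpha)>0$, and let $Y'\subsetneq Y$ be a closed analytic subset. Assume that for each $t>0$ there is a smooth $\chi_t\in\alpha+t[\omega]$ with $P_k(\chi_t)>0$ on $X$ for all $k<q$.

Then there are $\delta>0$ and a closed analytic set $Z$, with $Y'\cup Y_{\rm sing}\subseteq Z\subsetneq Y$, having the following property. For every smooth $\chi\in\alpha$ and every compact $K'\subseteq Y\setminus Z$, there is $v\in C_c^\infty(Y\setminus Z)$ such that at each $y\in Y\setminus Z$
\begin{equation}\label{glue}
\chi+dd^cv\geq s\chi+(1-s)(A+\delta\omega)\quad\text{on }T_yY,
\end{equation}
for some $s\in[0,1]$ and $A\in\overline\Gamma(T_yY)$, with $s=0$ if $y\in K'$.
\end{proposition}
\begin{proof}
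Let $\pi:\tilde Y\to Y$ be a resolution that is an isomorphism over $Y_{\rm reg}$, with a Kähler form $\eta\geq\pi^*\omega$. We omit $\pi^*$ from the notation. For $a\in\DD$ we write $h(a)$ for the value at $\pi_*a$ of the support function of $\Theta$. By Lemma \ref{lem:h}, $h$ is continuous and fibrewise concave, and $\{F_h\geq0\}=\overline\Gamma(T_yY)$ over $Y_{\rm reg}$.

The polynomial $m(t)=\int_{\tilde Y}P_q(\alpha+t[\eta])$ has nonnegative coefficients, by the assumption on $\chi_t$, and $m(0)>0$. Choose $\delta_0>0$ with $2\delta_0m'\le m$ on $[0,\infty)$. Fix a smooth $\chi_0\in\alpha$.

\smallskip
\emph{Step 1: an integral inequality.} A smooth positive $(q-1,q-1)$-form $\Omega$ determines a positive definite section $b$ of $\DD$ by $A\wedge\Omega=\langle b,A\rangle\,\eta\wedge\Omega$. Put
$$\Phi(\Omega):=\int_{\tilde Y}\big(\langle b,\chi_0\rangle-h(b)-\delta_0\big)\,\eta\wedge\Omega .$$
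We claim that $\Phi(\Omega)\geq0$ if $dd^c\Omega=0$.

Let $\ell(a)=\max\{s:a\geq sb\}$. This is a continuous, fibrewise concave function $\DD\to[0,1]$. It vanishes on singular $a$, and $\ell(b)=1$. Given $0<\eps<\delta_0$, Lemma \ref{lem:reg}(b) provides a regular $h'$ with
$$h+\delta_0\ell-2\eps\le h'\le h+\delta_0\ell-\eps .$$
If $a$ is singular, then $\pi_*a$ has rank less than $q$, so $\langle a,\chi_t\rangle\geq h(a)$ by Lemma \ref{lem:h}. Hence Theorem \ref{thm:pde} applies to $h'$ and $\chi_t-t\omega$ for $t<\eps$. It gives a form $\chi'\in\alpha$ on $\tilde Y$.

Suppose that $F_{h'}(\chi')=c\le0$. Put $t_1=2\eps-c$ and $\chi''=\chi'+t_1\eta$. Then $f:=F_h(\chi'')$ satisfies $0\le f\le\delta_0+\eps$. Over $Y_{\rm reg}$ we have $\chi''-f\eta\in\partial\Gamma(T_yY)$, so $P_q(\chi''-f\eta)=0$. By \eqref{mono},
$$P_q(\chi'')=\int_0^f\eta\wedge P_{q-1}(\chi''-s\eta)\,ds\le(\delta_0+\eps)\,\eta\wedge P_{q-1}(\chi'').$$
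Integration gives $m(t_1)\le(\delta_0+\eps)m'(t_1)$, contrary to the choice of $\delta_0$.

So $F_{h'}(\chi')>0$, and in particular $\langle b,\chi'\rangle>h(b)+\delta_0-2\eps$. Since $\int\chi'\wedge\Omega=\int\chi_0\wedge\Omega$, the claim follows as $\eps\to0$.

\smallskip
\emph{Step 2: duality.} The functional $\Phi$ is convex, homogeneous and continuous. By Step 1, the open convex cone $\{(\Omega,s):\Omega>0,\ s>\Phi(\Omega)\}$ is disjoint from $\ker dd^c\times\{0\}$. By Hahn-Banach, some continuous functional $T(\Omega)+\lambda s$ is positive on the cone and zero on the subspace. Taking $\Omega=\eta^{q-1}$ shows $\lambda>0$, and we normalize $\lambda=1$. Then $T+\Phi\geq0$ on positive forms.

The real $(1,1)$-current $T$ annihilates $\ker dd^c$, so it is closed and cohomologous to zero. Thus $T=dd^c\psi$. We have shown that
\begin{equation}\label{weak}
\langle a,\chi_0+dd^c\psi\rangle\geq h(a)+\delta_0\langle a,\eta\rangle
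\end{equation}
as distributions, for every smooth local semipositive field $a$. In particular $\psi$ is quasi-plurisubharmonic.

Add to $\psi$ a small multiple of a quasi-plurisubharmonic function with logarithmic poles along $\pi^{-1}(Y'\cup Y_{\rm sing})$, as in \cite[Lemma 2.1]{DP}. We may then assume that $\psi\le-1$, that \eqref{weak} holds with some $3\delta>0$ in place of $\delta_0$, and that the Lelong numbers $\nu$ of $\psi$ are at least $c_1>0$ on that set.

\smallskip
\emph{Step 3: gluing.} Choose finitely many coordinate balls $U_i'\Subset U_i$, each relatively compact in its chart, such that the $U_i'$ cover $\tilde Y$. Let $\psi_{i,r}=\psi*\varrho_r$ be the radial mollification at scale $r$ in chart $i$. Apply \eqref{weak} to constant $a$. By uniform continuity of $h$, we get $F_h(\chi_0+dd^c\psi_{i,r})\geq2\delta$ on $\overline U_i$ for small $r$. We claim that for small $r$
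\begin{equation}\label{compare}
\psi_{j,r}\geq\psi_{i,r}-C_0\frac{|\psi_{i,r}|}{|\log r|}\qquad\text{on }\overline U_i\cap\overline U_j .
\end{equation}

In chart $j$, choose a smooth $g$ such that $w=\psi+g$ is plurisubharmonic and negative. Let $\hat w(r)$ be its maximum on $\overline B(y,r)$. Choose $L\geq1$ such that balls of radius $r$ in chart $i$ lie in the concentric balls of radius $Lr$ in chart $j$. Apply the sub-mean value inequality on the ball of radius $2Lr$ about a point where $\hat w(Lr)$ is attained. Together with convexity of $\hat w$ in $\log r$, this gives
$$\hat w(3Lr)-w*\varrho_r(y)\le C\big(\hat w(3Lr)-\hat w(Lr)\big)\le C'\frac{|\hat w(3Lr)|}{|\log r|}.$$
Moreover $\psi_{i,r}(y)+g(y)\le\hat w(3Lr)+O(r)$ and $w*\varrho_r(y)=\psi_{j,r}(y)+g(y)+O(r)$. This proves \eqref{compare}.

Take smooth functions $\tau_i$ equal to $0$ on $U_i'$ and to $-1$ near $\partial U_i$, and take $\kappa>0$ with $\kappa\,dd^c\tau_i\geq-\delta\eta$. Put $c'=\min(c_1,\kappa/4C_0)$. By Siu's theorem the sets $\{\nu\geq c\}$ are analytic, so they are stationary as $c\uparrow c'$. Fix $0<c<c'$ with $\tilde Z:=\{\nu\geq c\}=\{\nu\geq c'\}$, and put $Z=\pi(\tilde Z)$. Then $\pi$ identifies $\tilde Y\setminus\tilde Z$ with $Y\setminus Z$.

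The slopes $(w*\varrho_{r_0}-w*\varrho_r)/\log(r_0/r)$ are continuous functions that decrease to $\nu$ as $r\downarrow0$. So $\psi_{i,r}-c\log r$ tends to $-\infty$ uniformly on $\tilde Z\cap\overline U_i$. By Dini's argument it tends to $+\infty$ uniformly on compact subsets of $\overline U_i\setminus\tilde Z$.

Now let $\chi=\chi_0+dd^c\varphi$ and $K'$ be given. Let $u_r(y)$ be the regularized maximum \cite[I.5.18]{Dem}, with parameter $\kappa/8$, of the numbers
$$\varphi(y)+c\log r\qquad\text{and}\qquad\psi_{i,r}(y)+\kappa\tau_i(y)\quad(y\in U_i).$$
Let $y\in\partial U_i$. If $\psi_{i,r}(y)<2c\log r$, then for small $r$ the $i$-th entry is far below the first one. Otherwise \eqref{compare} puts it at least $\kappa/2$ below the $j$-th entry, where $y\in U_j'$. In both cases it does not contribute near $y$. So $u_r$ is smooth.

For small $r$, only the first entry contributes near $\tilde Z$, and the first entry does not contribute near $K'$. The complex Hessian of a regularized maximum dominates a convex combination of those of the contributing entries. By concavity of $F_h$, the function $v=u_r-\varphi-c\log r$ satisfies \eqref{glue}.
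\end{proof}

\subsection{A Nakai-Moishezon criterion}
Call $\alpha$ \emph{positive} for $\Theta$ if it contains a smooth form lying in $\Gamma(T_xX)$ at every point. This condition is open in $(\Theta,\alpha)$. We will often use the expansion
\begin{equation}\label{expand}
I_V([\Theta],\alpha+t[\omega])=\sum_{k=0}^pI_{V,k}([\Theta],\alpha)\frac{t^{p-k}}{(p-k)!},\qquad p=\dim V.
\end{equation}

\begin{theorem}\label{thm:nakai}
Let $\Theta$ be convex. Then $\alpha$ is positive if and only if $([\Theta],\alpha)$ is semistable and has no null subvariety.
\end{theorem}
\begin{proof}
Necessity is clear. For sufficiency, let $t_0$ be the infimum of the $t\geq0$ for which $\alpha+t[\omega]$ is positive. By openness, it suffices to show that $\alpha_0=\alpha+t_0[\omega]$ is positive. By \eqref{expand}, Proposition \ref{prop:key} applies to $\alpha_0$ and every subvariety.

We show by Noetherian induction that for every closed analytic $W\subseteq X$, some smooth form in $\alpha_0$ lies in $\Gamma(T_xX)$ for all $x\in W$. This is clear if $W$ is finite. Otherwise write $W=Y\cup W'$, where $Y$ is a component of positive dimension and $W'$ is the union of the other components. Take $Z$ from Proposition \ref{prop:key}, with $Y'=Y\cap W'$. By induction some $\chi\in\alpha_0$ lies in $\Gamma(T_xX)$ on an open neighbourhood $U$ of $Z\cup W'$. With $K'=Y\setminus U$, the proposition gives $v$ such that $\chi+dd^cv\in\Gamma(T_yY)$ on $Y\setminus Z$.

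Extend $v$ to a smooth function with compact support in $X\setminus(Z\cup W')$. The set $K''=K'\cup(Y\cap\operatorname{supp}v)$ is compact in $Y\setminus Z$. Let $w\geq0$ be a smooth function, also supported in $X\setminus(Z\cup W')$, which vanishes on $Y$ and equals $\operatorname{dist}(\cdot,Y)^2$ near $K''$. Along $Y$ we have $dd^cw\geq0$, and on $K''$ its kernel is $T_yY$. By Lemma \ref{lem:ext} and compactness, $\chi+dd^c(v+tw)\in\Gamma(T_xX)$ on $K''$ for large $t$. The other points of $W$ lie in $U$, and there this form dominates $\chi$.
\end{proof}

\subsection{Finiteness of the null subvarieties}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We use only that $\Theta$ is convex and has the following property.
\begin{itemize}
\item[($*$)] For each subvariety $Y$ of dimension $q\geq2$ there is a convex $\Theta'$, equal to $\Theta$ in bidegrees $(k,k)$ with $k<q$, such that $I_Y([\Theta'],\alpha)>0$.
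\end{itemize}
By Lemma \ref{lem:compact} we may take $\Theta'=\Theta+\eps\omega^q$.

By Theorem \ref{thm:nakai}, for every $t>0$ there is $\chi_t\in\alpha+t[\omega]$ lying in $\Gamma(T_xX)$ everywhere. So Proposition \ref{prop:key} applies to $\Theta'$ and $Y$. It gives $\delta_Y>0$ and $Z_Y\subsetneq Y$, both independent of $t$. Take the function $v$ associated with $\chi=\chi_t-t\omega$ and a compact set $K'$.

On subspaces of dimension $k<q$, the forms $\Theta$ and $\Theta'$ define the same convex sets. So \eqref{glue} and \eqref{mono} give, on $k$-planes tangent to $Y$,
\begin{equation}\label{point}
P_k(\chi_t+dd^cv)\geq0\ \text{ on }Y\setminus Z_Y,\qquad P_k(\chi_t+dd^cv)\geq\delta_Y^k\,\omega^k/k!\ \text{ on }K'.
\end{equation}
Let $V\subseteq Y$ be a subvariety of dimension $p$ not contained in $Z_Y$. The function $v$ extends smoothly to $X$, so Stokes' theorem applies on $V$. Integrate \eqref{point} against $\omega^{p-k}$, let $K'$ exhaust $Y\setminus Z_Y$, and let $t\to0$. We get
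\begin{equation}\label{gap}
I_{V,k}(d)\geq\frac{\delta_Y^k}{k!}\int_V\omega^p\qquad\text{for }k\le\min(p,q-1).
\end{equation}

Start with $Y=X$, pass to the positive-dimensional components of $Z_Y$, and repeat, stopping at curves. This produces a finite set $\mathcal Y$ of subvarieties. Given $V$, let $Y\in\mathcal Y$ be minimal with $V\subseteq Y$. Either $V=Y$ is a curve, or $V\not\subseteq Z_Y$. So \eqref{gap} covers all pairs $(V,k)$ with $k\geq1$, except those with $V\in\mathcal Y$ and $k=\dim V$. This proves (2), and the finiteness in (1). If $V$ is null and homologous to $\sum a_iW_i$ with $a_i>0$, then $\sum a_iI_{W_i}(d)=0$. So every $W_i$ is null, and $V$ is rigid.

For (3), a linear relation would give nonzero cohomologous effective $\RR$-divisors $D,D'$, made of null divisors and with no common component. Write their currents of integration as $\gamma+dd^cf$ and $\gamma+dd^cf'$ with $\gamma$ smooth. The closed positive current $T=\gamma+dd^c\max(f,f')$ has zero generic Lelong number along every divisor, so it has no mass on $Z_X$. Pairing $T$ with \eqref{point}, for $Y=X$ and $k=n-1$, gives as before
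$$0=\int_DP_{n-1}(\alpha)\geq\frac{\delta_X^{n-1}}{(n-1)!}\int_D\omega^{n-1}>0,$$
a contradiction. If $X$ is projective, a general very ample divisor is not null by (1). So the null divisors do not span $NS(X)_\RR$.
\end{proof}

\subsection{Uniformity over compact sets}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:wall}]
Clearly (1) implies (2), and (2) implies (3) for any $\mathcal V_K$.

Assume (2). For small $\eps>0$ the form $\Theta+\eps\omega^n$ is admissible, and all its numbers $I_{V,k}$ are positive. By Theorem \ref{thm:nakai} there is $\chi\in\alpha$ with $P_k(\chi)>0$ for $k<n$. Let $h$ be the support function of $\Theta$. By Lemmas \ref{lem:h} and \ref{lem:reg}(a), Theorem \ref{thm:pde} applies to $h$ and $\chi$. Its first alternative would give $I_X(d)>0$. So $F_h(\chi')=c\le0$ for some $\chi'\in\alpha$, which means $\chi'+|c|\omega\in\partial\Gamma(T_xX)$ everywhere. Hence $I_X([\Theta],\alpha+|c|[\omega])=0$, and \eqref{expand} forces $c=0$. This proves (1).

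To construct $\mathcal V_K$, it suffices by compactness to find a suitable finite set near each $d_0=([\Theta],\alpha)\in K$.

Suppose that $d_0$ is semistable. Using harmonic representatives, for $d$ near $d_0$ we have
$$|I_{V,k}(d)-I_{V,k}(d_0)|\le C|d-d_0|\int_V\omega^{\dim V},$$
with $C$ independent of $V$. By Theorem \ref{thm:gap}, on a neighbourhood of $d_0$ condition (2) reduces to $I_{V_i}(d)>0$ for the proper null subvarieties $V_i$ of $d_0$. These are rigid and finite in number.

Suppose that $d_0$ is not semistable. Let $t_0>0$ be minimal such that $([\Theta],\alpha+t_0[\omega])$ is semistable. This class is not positive, because positivity is open. By Theorem \ref{thm:nakai} it has a null subvariety $V$, which is $X$ or is proper and rigid. The polynomial \eqref{expand} has the positive root $t_0$, so $I_{V,k}(d_0)<0$ for some $k$. Here $k<n$, since $I_X(d_0)=0$. This single inequality makes both (2) and (3) fail near $d_0$. The theorem follows.

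The semistable case also gives the first claim of the corollary. For the second, use $(\alpha,[\Theta_1],\dots,[\Theta_{n-1}])$ as coordinates on $\mathcal S$. If $\dim V_i=p$, the derivative of $I_{V_i}$ along $\alpha+t[\omega]$ is $I_{V_i,p-1}$. This is positive at $d_0$ by Theorem \ref{thm:gap}(2).
\end{proof}

\section{The J-equation and generalised Monge-Ampère equations}\label{sec:gMA}

Let $\Theta$ be a polynomial in a Kähler form $\theta$ with constant coefficients. Write $P_p(t\theta)=f_p(t)\theta^p$, so that $f_p'=f_{p-1}$, and let $r_p$ be the largest real root of $f_p$. We use two known results.
\begin{itemize}
\item If the roots exist and $r_1\le\dots\le r_n$, then $\Theta$ is convex. This is due to Lin \cite{Lin}; see also \cite[Section 2]{FLZZ1}.
\item If moreover $r_{n-1}<r_n$ and $I_X=0$, then conditions (1) and (2) of Theorem \ref{thm:main} are equivalent \cite[Theorem 1.1]{FLZZ1}.
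\end{itemize}
Neither is needed for the J-equation, which is admissible.

\begin{proof}[Proof of Theorem \ref{thm:gMA}]
For $\Theta=1-\sum c_k\theta^k$ with $c_k\geq0$ we have
$$p!\,t^{-p}f_p(t)=1-\sum_{k\le p}c_k\frac{p!}{(p-k)!}t^{-k}.$$
So $r_{q-1}<r_q$ unless $c_1=\dots=c_q=0$, in which case both roots vanish. Hence $\Theta$ is convex. On $K$ some $c_k$ is positive, so solvability is equivalent to condition (2).

We check ($*$) at a semistable datum. If $c_1=\dots=c_q=0$, take $\Theta'=\Theta$, since $\alpha$ is Kähler. Otherwise take $\Theta'=\Theta+\eps\theta^q-\sum_{k>q}C_k\theta^k$. For $\eps$ small and the $C_k$ successively large, its roots are still ordered. So the conclusions of Theorem \ref{thm:gap} hold, and semistable points of $K$ are treated as in the proof of Theorem \ref{thm:main}.

Suppose that $d\in K$ is not semistable. Let $d_s$ be obtained by multiplying every $c_k$ by $s\in[0,1]$. The class $\alpha$ is positive at $s=0$. Let $s_0<1$ be the largest $s$ for which $d_s$ is semistable. By openness of positivity and Theorem \ref{thm:nakai}, $d_{s_0}$ has a null subvariety $V$, which is rigid. The function $I_V(d_s)$ is affine in $s$, positive at $0$, and zero at $s_0$. So $I_V(d)<0$. In particular $V\neq X$, and $V$ obstructs solvability near $d$. Compactness of $K$ finishes the proof.
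\end{proof}

\begin{remark}\label{rem:top}
The last paragraph shows that for these equations $d$ is semistable as soon as $I_V(d)\geq0$ for all $V$.
\end{remark}

\section{Two examples on threefolds}\label{sec:ex}

Let $S$ be the blowup of $\PP^2$ in nine very general points. It has infinitely many $(-1)$-curves. For each such curve $C$, the pullback of the ample cone under the contraction of $C$ is open in $C^\perp$. Its elements are positive on every other irreducible curve.

\subsection{Failure of finite testing: proof of Theorem \ref{thm:sharp}(1)}
Let $L$ be ample on $S$, and let $p:X=\PP(\mathcal O\oplus L)\to S$ be the bundle of rank one quotients. The class $\tau=c_1(\mathcal O(1))$ is nef and relatively ample, $\tau^3>0$, and $\tau$ is trivial on a section of $p$. So $\alpha=\tau+p^*\gamma$ is Kähler if and only if $\gamma\in\mathcal C_S$.

Let $\gamma$ range over a small closed ball about $0$ in $H^{1,1}(S,\RR)$. Put $\Theta=1-c\,\omega^3/6$, where $c=\alpha^3/[\omega]^3>0$. This is a limit of the forms $\Theta-\eps\omega$, which are admissible by Proposition \ref{prop:ex}(1). By Yau's theorem \cite{Yau}, \eqref{eq} is solvable if and only if $\gamma\in\mathcal C_S$. Inside the ball, the boundary of this set contains open pieces of infinitely many hyperplanes. So it is not contained in the zero set of a nonzero polynomial. Since each $I_{V,k}$ is polynomial in $\gamma$, finitely many of them cannot define the solvable locus. \qed

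\subsection{Many walls through one point: proof of Theorem \ref{thm:sharp}(2)}
Choose distinct $(-1)$-curves $C_1,\dots,C_N\subset S$ and distinct points $y_1,\dots,y_N\in\PP^3$. Let $B\subset\PP^3\times S$ be the union of the curves $B_i=\{y_i\}\times C_i$. Let $L$ be very ample on $S$, and put $\mathcal L=(\mathcal O(1)\boxtimes L)^m$ with $m$ large. Let $X$ be the common zero locus of two general sections of the globally generated sheaf $\mathcal I_B\otimes\mathcal L$.

Along the curve $B$, their differentials are general sections of a globally generated bundle of rank four, so they are everywhere independent. By Bertini's theorem, both hypersurfaces and $X$ are smooth. By the Lefschetz theorem, $\rho(X)=h^{1,1}(X)=11$.

The fibres of $g:X\to\PP^3$ over the $y_i$ have dimension one. We claim that all other fibres are finite. For $y\notin\{y_i\}$, the sections vanishing on $B$ restrict onto $H^0(\{y\}\times S,L^m)$. Vanishing on a given curve imposes at least four conditions on a section of $L^m$, as $m\geq3$. So the pairs of sections with a common curve have codimension at least $4>\dim\PP^3$, which proves the claim.

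Let $\tau$ be the pullback by $g$ of the hyperplane class, so that $\tau^3>0$, and let $\xi$ be an ample divisor on $X$. For large $l$ the sheaf $g_*\mathcal O(-\xi)\otimes\mathcal O(l)$ is globally generated. Hence $l\tau-\xi$ is free outside the curves $g^{-1}(y_i)$, and its restriction to any surface is effective.

Consider the J-equation, normalized so that $\Theta=1-\theta$, and put $\sigma=\alpha-\beta$. Then
$$P_1(\alpha)=\sigma,\qquad2P_2(\alpha)=\alpha(\sigma-\beta),\qquad6P_3(\alpha)=\sigma^3-3\sigma\beta^2-2\beta^3 .$$
Take $\beta=\tau+\eps\xi$ and $\sigma=\lambda\tau$. Since $2$ is a simple root of $\lambda^3-3\lambda-2$, for small $\eps>0$ there is $\lambda$ near $2$ with $I_X=0$. Call this datum $d_0$. The class $\sigma-\beta$ is a positive combination of $l\tau-\xi$ and $\xi$, so $I_D(d_0)>0$ for every surface $D$. For a curve $C$ we have $I_C(d_0)=\lambda\tau\cdot C\geq0$. By Remark \ref{rem:top}, $d_0$ is semistable. Its proper null subvarieties are the curves contracted by $g$, and these include the $B_i$.

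Let $\sigma$ vary near $\lambda\tau$, and rescale $\beta$ to keep $I_X=0$. By Corollary \ref{cor:wall}, the solvable locus in this slice is locally the polyhedral cone where $\sigma\cdot C>0$ for all contracted curves $C$. The classes on $S$ described at the start of this section show that the $B_i$ define $N$ distinct facets of this cone. By Theorem \ref{thm:gap}(2), an inequality $I_{V,k}>0$ with $k<3$ holds throughout a neighbourhood of $d_0$, unless $V$ is a contracted curve and $k=1$. Such an inequality accounts for at most one facet. So at least $N$ inequalities are needed. \qed

\smallskip
In this example $\lambda\tau$ is big. A neighbourhood of it therefore lies in the convex hull of $k=12$ big classes, so the bound $k\rho(X)$ of \cite{KSD1} has no analogue on threefolds.

\begin{thebibliography}{99}
\bibitem{BK} Z. B\l ocki, S. Ko\l odziej, On regularization of plurisubharmonic functions on manifolds, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.
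\bibitem{Chen} G. Chen, The J-equation and the supercritical deformed Hermitian-Yang-Mills equation, Invent. Math. 225 (2021), 529--602.
\bibitem{CNX} G. Chen, S. Nie, Y. Xu, A numerical criterion for complex Hessian type equations on projective manifolds, arXiv:2608.03815.
\bibitem{CLT} J. Chu, M.-C. Lee, R. Takahashi, A Nakai-Moishezon type criterion for supercritical deformed Hermitian-Yang-Mills equation, arXiv:2105.10725.
\bibitem{CJY} T. Collins, A. Jacob, S.-T. Yau, $(1,1)$ forms with specified Lagrangian phase: a priori estimates and algebraic obstructions, Camb. J. Math. 8 (2020), 407--452.
\bibitem{DaP} V. Datar, V. Pingali, A numerical criterion for generalised Monge-Ampère equations on projective manifolds, Geom. Funct. Anal. 31 (2021), 767--814.
\bibitem{Del} R. Delloque, On polynomial complex Hessian equations I: non-linear non-spectral elliptic Hessian equations on Riemannian manifolds, arXiv:2610.06529.
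\bibitem{Dem} J.-P. Demailly, Complex analytic and differential geometry, online book.
\bibitem{DP} J.-P. Demailly, M. P\u aun, Numerical characterization of the Kähler cone of a compact Kähler manifold, Ann. of Math. 159 (2004), 1247--1274.
\bibitem{DMS} R. Dervan, J. B. McCarthy, L. M. Sektnan, Z-critical connections and Bridgeland stability conditions, arXiv:2012.10426.
\bibitem{FM} H. Fang, B. Ma, On a fully nonlinear elliptic equation with differential forms, Adv. Math. 454 (2024), 109867.
\bibitem{FLZZ1} J. Fu, X. Li, D. Zhang, Z. Zhang, Nakai-Moishezon type criteria for Hessian type equations on compact Kähler manifolds, arXiv:2609.40238.
\bibitem{FLZZ2} J. Fu, X. Li, D. Zhang, Z. Zhang, On semistable Hessian type equations, arXiv:2611.41861.
\bibitem{FYZZ} J. Fu, S.-T. Yau, D. Zhang, Z. Zhang, Divisorial rigidity and regularity of boundary cases for the supercritical LYZ equation, arXiv:2609.25553.
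\bibitem{FZ} J. Fu, Z. Zhang, Boundary cases of the J-equation: divisorial rigidity and a global $C^0$ estimate, arXiv:2608.29736.
\bibitem{KSD1} S. Khalid, Z. Sjöström Dyrefelt, The set of destabilizing curves for deformed Hermitian Yang-Mills and Z-critical equations on surfaces, arXiv:2210.06374.
\bibitem{KSD2} S. Khalid, Z. Sjöström Dyrefelt, Wall-chamber decompositions for generalised Monge-Ampère equations, arXiv:2412.20089.
\bibitem{Lam} A. Lamari, Courants kählériens et surfaces compactes, Ann. Inst. Fourier 49 (1999), 263--285.
\bibitem{Lin} C.-M. Lin, On the convexity of general inverse $\sigma_k$ equations, J. Funct. Anal. 285 (2023), and corrigendum.
\bibitem{Liu} J. Liu, Finiteness of null subvarieties and optimal destabilizers for the J-equation, arXiv:2609.14713.
\bibitem{Pop} D. Popovici, Sufficient bigness criterion for differences of two nef classes, Math. Ann. 364 (2016), 649--655.
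\bibitem{SSD} P. Sivaram, Z. Sjöström Dyrefelt, Finiteness and rigidity of optimal destabilizing subvarieties for the J-equation, arXiv:2608.31122.
\bibitem{Song} J. Song, Nakai-Moishezon criterions for complex Hessian equations, arXiv:2012.07956.
\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove, X. Yang, $C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry, Calc. Var. Partial Differential Equations 54 (2015), 431--453.
\bibitem{Wei} B. Weinkove, Convergence of the J-flow on Kähler surfaces, Comm. Anal. Geom. 12 (2004), 949--965.
\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge-Ampère equation I, Comm. Pure Appl. Math. 31 (1978), 339--411.
\bibitem{Yuan} Y. Yuan, Global solutions to special Lagrangian equations, Proc. Amer. Math. Soc. 134 (2006), 1355--1358.
\end{thebibliography}

\end{document}
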